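\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\ls}{\log^{\star}}
\newcommand{\Emp}{{\cal F}}
\newcommand{\Ex}{\mathrm{E}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newenvironment{proof}{\par\noindent{\bf Proof:} }{ $\diamondsuit$\par\medskip}

\begin{document}

\title{SEPARATORS REMOVE THE $\ls n$ FROM\\ ACCELERATED RANDOMIZED ALGORITHMS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Devillers showed that a randomized incremental construction takes $O(n\ls n)$
expected time if the conflicts of a random sample can be found in linear time.
We obtain $O(n)$ when consecutive objects are linked in a planar map, as they are
in all his applications. We also prove that his hypotheses alone allow nothing
better than $O(n\ls n)$.

The trapezoidal map of $h$ polygonal chains with $n$ edges and $X$ crossings is
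thus computed in optimal $O(n+X+h\log h)$ expected time, which answers a question
of Chazelle with a randomized algorithm. Further applications are the convex hull
of points in space knowing a spanning forest of its edges, the Delaunay
triangulation knowing a partly wrong spanning tree, and the skeleton of a polygon
with holes.
\end{abstract}

\section{Introduction}

Many geometric structures cost $\Theta(n\log n)$ on unorganized data, but become
cheaper when the data come with additional information, such as their order along
a polygon. Random sampling exploits this information almost optimally. After the
$O(n\ls n)$ algorithms of Clarkson, Tarjan and Van Wyk~\cite{ctv} and of
Seidel~\cite{seidel} for triangulating a polygon, Devillers~\cite{dev} proved a
general theorem: if a sample of size $r$ has $O(r)$ empty regions on average, and
if their conflicts with all $n$ objects can be found in $O(n)$ expected time, then
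the whole construction takes $O(n\ls n)$ expected time.

His three applications now have linear solutions, each by a method of its own. They
are the triangulation of a simple polygon~\cite{chazelle,agr,di}, its
skeleton~\cite{csw}, and the Delaunay triangulation knowing the minimum spanning
tree~\cite{cw}. In neighboring problems the iterated logarithm has remained.

The best known example is a polygonal chain with $X$ self-crossings.
Chazelle~\cite{chazelle} asked whether they can be found in $O(n+X)$ time, and
Chan~\cite{chan} lists the question as open in 2026. For $h$ chains, the known
expected bounds are $O(n\ls n+h\log h+X)$, by Clarkson, Cole and
Tarjan~\cite{cct}, and $O(n+h\log h+X\log^{(c)}n)$ for any fixed number $c$ of
iterations of the logarithm, by Eppstein, Goodrich and Strash~\cite{egs} and
Chan~\cite{chan}. The deterministic bounds are $O(n\log n+X)$~\cite{ce} and
$O(n+h\log h+Xn^{\varepsilon})$~\cite{chan}. None is linear for $X=\Theta(n)$.
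Similarly, Chazelle and Mulzer~\cite{cm} compute the convex hull of $n$ vertices of
a 3-polytope inducing $h$ connected components in $O(n\ls n+h\log h)$ expected
time. Cabello, Chan and Giannopoulos~\cite{ccg} compute a Delaunay triangulation,
or a minimum spanning tree, from a spanning tree with $D$ wrong edges in
$O((n+D\log n)\ls n)$ expected time. They reach $O(n+D\log n)$ when a whole
triangulation is supplied, and ask whether their remaining $\ls n$ factors can be
removed.

This paper removes the factor from the general theorem, under a locality condition
(Theorem~\ref{main}). The three bounds above become $O(n+X+h\log h)$,
$O(n+h\log h)$ and $O(n+D\log n)$, and all three are optimal. We also show that
some extra condition is necessary: if the conflict computation is a black box,
then $\Omega(n\ls n)$ is a lower bound (Theorem~\ref{lower}).

The earlier $O(n\ls n)$ algorithms follow the whole input through the map of a
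sample, $\ls n$ times. We never do so. To double a sample of size $r$, we locate
only the $r$ new objects, each one starting from a neighbor in the input order.
The input seldom meets the separators of the large pieces of the map, so such a
search usually stays in a small piece and costs $O(\log\frac nr)$ on average.
These costs add up to $O(n)$.

Several ingredients are borrowed. Point location by separators goes back to Lipton
and Tarjan~\cite{lt}, and our structure rests on Goodrich's linear-time
decomposition~\cite{goodrich}. Iacono and Langerman~\cite{il} studied location from
a previous query, with a geometric notion of distance. Separators of the map of a
sample are used in~\cite{egs,chan,ccg} to cut the input into subproblems. Doubling
rounds in which the new objects are visited in a spatially coherent order appear
in~\cite{brio,buchin}. What is new here is the search structure of
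Lemma~\ref{finger} and its analysis along the input.

\section{Conflict Graphs and Maps}

\subsection{Description of the Problem}

We use the setting of Clarkson and Shor~\cite{cs}, on a real RAM. Logarithms are
binary. The input is a set $S$ of $n$ {\em objects}. A {\em region} $F$ is
{\em defined} by at most $b$ objects, where $b$ is a constant, and is {\em in
conflict} with $n_F$ other objects of $S$. A given set of objects is the defining
set of $O(1)$ regions. For $R\subset S$, let $\Emp(R)$ be the set of {\em empty}
regions of $R$: those defined by objects of $R$ and in conflict with no object of
$R$. We want $\Emp(S)$.

A {\em sample} of size $r$ is a uniformly random $r$-subset of $S$. We fix a
nondecreasing function $\varphi$, with $\varphi(r)\geq r$, such that
$\Ex\,|\Emp(R)|\leq\varphi(r)$ for a sample $R$ of any size $r\geq1$. We put
\[
\Phi=\sum_{k=0}^{\lceil\log n\rceil}\varphi\left(\min(2^k,n)\right).
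\]
Thus $\Phi=O(n)$ when $\varphi$ is linear.

\subsection{Update Conditions}

The incremental algorithm inserts the objects in random order. It maintains
$\Emp(R)$ for the current set $R$, together with the {\em conflict graph}, which
joins each of these regions to the waiting objects in conflict with it. We assume
the usual update conditions~\cite{cs,dev}, in the following form. A conflict is
tested in constant time. An insertion, including the update of the conflict graph,
takes time $O(1+k)$, where $k$ is the number of edges of the conflict graph
incident to the regions it destroys.

\subsection{Locality Conditions}

Fix a triangle or a rectangle, called the {\em domain}. A {\em map} is a
subdivision of the domain into closed convex polygons, its {\em cells}, stored as
a plane graph. Its {\em size} is its number of edges. Two cells are {\em adjacent}
if they share an edge, and a set of cells is {\em connected} if it is connected
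for this relation. The cells met by a curve interior to the domain form a
connected set.

Each object $O$ has an {\em anchor} $a(O)$, a point interior to the domain. The
objects are given as a sequence $O_1,\ldots,O_n$, which is the concatenation of
$h$ {\em runs}. To each nonempty $R\subset S$, of size $r$, corresponds a map
$M(R)$, subject to three conditions. In (L2) and (L3) the expectation is taken
over a sample of size $r$.

\begin{description}
\item[(L1)] Once $R$ has been inserted, $M(R)$ can be built in
$O(r+|\Emp(R)|)$ time, together with a cell containing $a(O)$ for each $O\in R$.
\item[(L2)] For $O\notin R$, given any cell containing $a(O)$, the regions of
$\Emp(R)$ in conflict with $O$ can be listed in time at most $c(R,O)$, where
$\Ex\sum_{O\notin R}c(R,O)=O(\frac nr\varphi(r))$.
\item[(L3)] Whenever $O_i$ and $O_{i+1}$ are in the same run, there is a connected
set of cells $L_i$, called a {\em leg}, which includes every cell containing
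$a(O_i)$ or $a(O_{i+1})$. The number $w(\Delta)$ of legs including the cell
$\Delta$ satisfies
\[
\Ex\sum_{\Delta}w(\Delta)^2=O\left(\left(\frac nr\right)^2\varphi(r)\right).
\]
\end{description}

The runs and the legs occur only in the analysis, and the algorithm does not need
to know them. By Lemma~\ref{moments} below, (L2) holds if the conflicts of $O$ are
listed in time linear in their number. By the same lemma, (L3) holds if each
region accounts for $O(1)$ cells, and each of these lies only on legs $L_i$ such
that $O_i$ or $O_{i+1}$ defines the region or is in conflict with it.

\section{Analysis}

\subsection{Doubling a Sample}

\begin{lemma}[Clarkson and Shor~\cite{cs}]\label{moments}
For $c\in\{1,2\}$ and a sample $R$ of size $r$,
\[
\Ex\sum_{F\in\Emp(R)}(1+n_F)^c=O\left(\left(\frac nr\right)^c\varphi(r)\right).
\]
\end{lemma}

The next lemma is a standard backwards analysis.

\begin{lemma}\label{double}
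Let $R$ and $R'$ consist of the first $r$ and the first $r'$ objects of the random
order, with $r<r'\leq2r$. If the conflict graph between $\Emp(R)$ and
$R'\setminus R$ is known, then $R'\setminus R$ is inserted in $O(\varphi(r'))$
expected time.
\end{lemma}
\begin{proof}
Only the objects of $R'$ are regarded as waiting. By the update conditions, the
time is $O(r)$ plus a constant for each edge that ever belongs to the conflict
graph.

Let $R_j$ be the set of the first $j$ objects, $r\leq j<r'$. Given $R_j$, any other
object lies in $R'$ with probability $\frac{r'-j}{n-j}\leq\frac{r'}n$. By
Lemma~\ref{moments}, the expected size of the conflict graph at step $j$ is
$\frac{r'}n\,O(\frac nj\varphi(j))=O(\varphi(r'))$. This bounds the initial graph.
Given $R_j$ and $R'$, with $j>r$, a region of $\Emp(R_j)$ was created at step $j$
with probability at most $b/j$. So step $j$ creates $O(\varphi(r')/r)$ edges on
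average, and there are at most $r$ steps.
\end{proof}

\subsection{Locating a Point from a Finger}

We need two published results.
\begin{itemize}
\item (Goodrich~\cite{goodrich}.) For a planar graph with $m$ vertices, a
{\em separator decomposition} can be computed in $O(m)$ time. This is a binary
tree whose nodes $\nu$ represent vertex sets $V_\nu$, the root representing all
vertices. Each $V_\nu$ is partitioned into a separator $C_\nu$ of size
$O(\sqrt{|V_\nu|})$, stored at $\nu$, and the sets of the children of $\nu$. These
have size at most $\frac23|V_\nu|$, and no edge joins one to the other.
\item (Sarnak and Tarjan~\cite{st}.) A set of $k$ noncrossing segments can be
preprocessed in $O(k\log 2k)$ time so that the first segment above a query point
is found in $O(\log 2k)$ time.
\end{itemize}

\begin{lemma}\label{finger}
A map of size $N$ can be preprocessed in $O(N)$ time, and its cells given weights
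$\sigma(\Delta)\geq1$ with $\sum_\Delta\sigma(\Delta)^{1/4}=O(N)$, so that the
following holds. Given a cell $\Delta_0$, the {\em finger}, and a point $x$
interior to the domain, a cell containing $x$ is found in time
$O(\log 2\sigma(L))$. Here $L$ is any connected set of cells including $\Delta_0$
and all cells containing $x$, and $\sigma(L)=\max_{\Delta\in L}\sigma(\Delta)$.
In particular the time is always $O(\log N)$.
\end{lemma}
\begin{proof}
{\em Weights.} Triangulate each cell by joining an interior point to all the
vertices on its boundary. On each side of the domain erect a flat triangle, and
join its apex to all the vertices of that side. We get a triangulation with
$m=O(N)$ triangles and only $O(1)$ outer edges. Its dual graph is planar, of degree
at most 3. Compute a separator decomposition of this graph, and the sizes
$|V_\nu|$. For a triangle $v\in C_\nu$ put $s(v)=|V_\nu|$. Let $\sigma(\Delta)$ be
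the maximum of $s$ over the triangles of $\Delta$.

The sets $V_\nu$ with size in $[y,\frac32y)$ are pairwise disjoint, so their
separators contain $O(m/\sqrt y)$ triangles in all. Summing a geometric series
gives
\begin{equation}\label{tail}
\#\{v:\ s(v)>t\}=O(m/\sqrt t)\qquad(t\geq1).
\end{equation}
Hence $\sum_\Delta\sigma(\Delta)^{1/4}\leq\sum_v s(v)^{1/4}
=O(\sum_{i\geq0}2^{i/4}\,m\,2^{-i/2})=O(N)$.

{\em Pieces.} Let $t_0=1$, $t_1=2$ and $t_{j+1}=t_j^2$ for $j\geq1$, stopping at
the first $t_J\geq m$. The {\em $j$-pieces} are the maximal sets $V_\nu$ of size at
most $t_j$, and the singletons $\{v\}$ with $s(v)>t_j$. They partition the
triangles and refine the $(j+1)$-pieces. The 0-pieces are single triangles, and
there is only one $J$-piece. The $j$-piece of a given triangle is found in
$O(\log 2t_j)$ time by climbing the tree.

If $u$ and $v$ are adjacent triangles, then the node storing one of them is equal
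to or an ancestor of the node storing the other. Therefore
\begin{equation}\label{same}
\text{adjacent triangles $u,v$ with $s(u),s(v)\leq t_j$ lie in the same $j$-piece.}
\end{equation}
Call an edge a {\em $j$-border} if it is an outer edge or separates two $j$-pieces.
By (\ref{tail}) and (\ref{same}), there are $O(m/\sqrt{t_j})$ such edges for $j<J$.
Every $(j+1)$-border is a $j$-border, so each list of borders is obtained by
filtering the preceding one.

{\em Preprocessing.} For $j\geq1$ and each $j$-piece $P$, let $B(P)$ be the set of
$(j-1)$-borders that are edges of triangles of $P$. It has at most $3t_j$ elements,
and we preprocess it for vertical ray shooting. With each edge we record the
$j$-piece and the $(j-1)$-piece of the triangle below it, if there is one. Each
$(j-1)$-border lies in at most two sets $B(P)$ and costs $O(\log t_j)$, so the
total time is
\[
O\left(\sum_{j=1}^{J}\frac{m\log t_j}{\sqrt{t_{j-1}}}\right)=O(m).
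\]

{\em Search.} Perturb $x$ symbolically, so that it is on no edge and on no vertical
line through a vertex. To {\em probe} a $j$-piece $P$, find the first edge $e$ of
$B(P)$ above $x$. The set $B(P)$ contains the boundary of $P$ and of every
$(j-1)$-piece in $P$, and the ray crosses none of these before reaching $e$. So
$x$ lies in $P$ if and only if $e$ exists and the triangle below $e$ belongs to
$P$. In that case $x$ lies in the $(j-1)$-piece of that triangle. A probe takes
$O(\log t_j)$ time.

Choose a triangle of $\Delta_0$ and probe its $j$-piece for $j=1,2,\ldots$ until
one contains $x$. Then descend to a 0-piece by one probe per level. If the ascent
stops at level $j$, the time is $O(\sum_{i\leq j}\log t_i)=O(\log t_j)$.

The triangles of the cells of $L$ form a connected subgraph of the dual graph, on
which $s\leq\sigma(L)$. By (\ref{same}) they lie in one $j$-piece as soon as
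$t_j\geq\sigma(L)$. The ascent therefore stops with $t_j\leq\max(2,\sigma(L)^2)$.
For the last assertion, let $L$ be the set of all cells.
\end{proof}

A single search may be slow even when $L$ is small. A family of searches is fast on
average unless the sets $L$ pile up on a few cells.

\begin{lemma}\label{batch}
Consider at most $r$ searches in a map of size $N$. Suppose that their sets $L$ can
be chosen so that each cell $\Delta$ belongs to at most $2w(\Delta)$ of them, and
let $W=\sum_\Delta w(\Delta)^2$. Then the searches take
$O\left(r\log\left(2+\frac{N+W}r\right)\right)$ time in all.
\end{lemma}
\begin{proof}
Let $y_i=\sigma(L)^{1/8}$ for the $i$th search, and complete with $y_i=1$ to get
$r$ numbers. Bounding each maximum by a sum,
\[
\sum_iy_i\leq r+\sum_\Delta 2w(\Delta)\sigma(\Delta)^{1/8}
\leq r+\sum_\Delta\left(w(\Delta)^2+\sigma(\Delta)^{1/4}\right)=r+W+O(N).
\]
The time is $O(r+\sum_i\log y_i)$, and by concavity
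$\sum_i\log y_i\leq r\log(\frac1r\sum_iy_i)$.
\end{proof}

\section{Accelerated Algorithms}

\subsection{The Algorithm}

Draw a random insertion order and insert the first object. Then perform a
{\em round} for each $r=1,2,4,\ldots$ smaller than $n$. In this round, $R$ and $R'$
are the first $r$ and the first $r'=\min(2r,n)$ objects of the random order. All
the sets $R'$ are listed beforehand in the order of the input sequence. Filtering
each list from the next larger one does this in $O(n)$ total time.

\begin{enumerate}
\item Build $M(R)$ and preprocess it by Lemma~\ref{finger}.
\item Scan $R'$ in the order of the input sequence. For each $O\in R'\setminus R$,
locate $a(O)$ by two searches. The finger of the first is the cell known for the
preceding object of $R'$. The finger of the second is the cell known for the next
object of $R$. At least one of these objects exists. Run the searches alternately,
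and stop when either ends.
\item From the cells found, compute the conflict graph between $\Emp(R)$ and
$R'\setminus R$ by (L2).
\item Insert the objects of $R'\setminus R$ in the random order.
\end{enumerate}

\begin{theorem}\label{main}
Under the update conditions and the locality conditions, this algorithm computes
$\Emp(S)$ in $O(\Phi+h\log h)$ expected time. In particular, the expected time is
$O(n)$ if $\varphi(r)=O(r)$ and there is a single run.
\end{theorem}
\begin{proof}
Let $N$ be the size of $M(R)$. By (L1), $\Ex N=O(\varphi(r))$, and Step 1 takes
$O(\varphi(r))$ expected time. Given $R$, any other object is in $R'$ with
probability at most $2r/n$, so by (L2) the same bound holds for Step 3. Step 4 takes
$O(\varphi(r'))$ expected time by Lemma~\ref{double}.

In Step 2 we may charge each object for either one of its two searches. There are
three cases.
\begin{itemize}
\item The preceding object of $R'$ is in the run of $O$. We charge the first
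search, taking for $L$ the union of the legs between that object and $O$.
\item $O$ is the first object of $R'$ in its run, and this run contains an object
of $R$. Then the next object of $R$ is in the run. We charge the second search,
taking for $L$ the union of the legs between $O$ and that object.
\item $O$ is the first object of $R'$ in its run, and this run contains no object
of $R$. The search costs $O(\log N)=O(\log n)$, as $N=O(n^b)$. This happens at
most once per run in the whole execution.
\end{itemize}
In the first two cases $L$ is connected, because consecutive legs share the cells
containing their common anchor. Within a round, a leg is used at most once in the
first case and at most once in the second. So Lemma~\ref{batch} applies, with the
function $w$ of (L3). By Jensen's inequality, the expected cost of these searches
is
\[
O\left(r\log\left(2+\frac{\Ex(N+W)}r\right)\right)
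=O\left(r\log\left(2+\frac{n^2}{r^2}\cdot\frac{\varphi(r)}r\right)\right)
=O\left(r\log\frac{2n}r+\varphi(r)\right).
\]
Over the powers of two $r<n$, the terms $r\log\frac{2n}r$ add up to $O(n)$. The
total is thus $O(\Phi+h\log n)$. Finally $h\log n\leq h\log h+n$ and $n\leq\Phi$.
\end{proof}

\subsection{A Lower Bound without Locality}

It is natural to hope for $O(n)$ under the hypotheses of Devillers's theorem alone.
We show that this is impossible.

Let the objects be $n$ distinct real numbers. Let the regions be the intervals
between two of them, or between one of them and infinity, each in conflict with the
numbers inside it. Then $\varphi(r)=r+1$, the update conditions hold, and computing
$\Emp(S)$ is sorting. The remaining hypothesis of his theorem is supplied by an
{\em oracle}. It receives an increasing list of some of the numbers, and tells for
each of the $n$ numbers where it falls in the list. A call costs $n$ and a
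comparison costs 1. The list need not be a random sample. Requiring it to be
increasing is harmless, since checking this costs less than a call.

\begin{theorem}\label{lower}
Any randomized algorithm that sorts with comparisons and this oracle has expected
cost $\Omega(n\ls n)$ on a uniformly random permutation.
\end{theorem}
\begin{proof}
Fixing the random bits, we may assume that the algorithm is deterministic. For an
integer $k\geq2$ define powers of two by
\[
B_{k+1}=1,\qquad B_{j-1}=2^{8k^2B_j}\quad(1\leq j\leq k+1).
\]
For $j\leq k$ we have $B_j\geq8k^2$, hence $B_{j-1}\leq2^{2^{B_j}}$. So
$\ls B_0=O(k)$, and for large $n$ we can choose $k=\Omega(\ls n)$ with
$B_0\leq n/4$. We prove that the cost exceeds $kn$ with probability at least $1/2$.

Fix a string $z$ of $kn$ bits. The {\em $z$-execution} answers the comparisons by
the successive bits of $z$, and the oracle calls truthfully. It {\em succeeds} if
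it makes at most $kn$ comparisons and $k$ calls, all its lists are increasing, and
its output is correct. Otherwise it is stopped at the first violation. Adding empty
calls if necessary, let $\Lambda_1,\ldots,\Lambda_k$ be its lists, and let
$\Lambda_{k+1}$ be its output. A true execution of cost at most $kn$ is a successful
$z$-execution for some $z$.

Set aside the $(n\bmod B_0)$ largest numbers, and call them {\em exposed} at step
0. Cut the other ranks into consecutive {\em $j$-blocks} of length $B_j$. These
refine the $(j-1)$-blocks. At step $j$, $1\leq j\leq k$, the numbers exposed earlier
remain exposed, and we expose in addition every $j$-block containing an element of
$\Lambda_j$. Let $I_j$ be the information consisting of the ranks of the exposed
numbers and the $j$-block of every other number.

By induction on $j$, the list $\Lambda_j$ is determined by $I_{j-1}$. The
information $I_j$ determines $I_{j-1}$, whether $\Lambda_j$ is increasing, and the
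answer of the oracle. Reordering the numbers inside an unexposed $j$-block does not
change $I_j$. So, given $I_j$, the orders inside these blocks are uniform and
independent.

For $1\leq j\leq k+1$, let $m_j$ be the number of elements of $\Lambda_j$ not
exposed at step $j-1$. Call step $j$ {\em large} if $m_j\geq n/(2kB_j)$, an event
determined by $I_{j-1}$. These elements lie in at most $g=n/B_{j-1}$ unexposed
$(j-1)$-blocks, say $\mu_\beta$ of them in block $\beta$. We use
$\mu!\geq(\mu/e)^\mu$ and the convexity of $\mu\log\mu$. Given $I_{j-1}$, the list
of a large step is increasing with probability at most
\[
\prod_\beta\frac1{\mu_\beta!}\leq\left(\frac{eg}{m_j}\right)^{m_j}
\leq\left(\frac{2ekB_j}{B_{j-1}}\right)^{m_j}
\leq2^{-4k^2B_jm_j}\leq2^{-2kn}.
\]
A step $j\leq k$ that is not large exposes at most $m_jB_j<n/(2k)$ new numbers. If
none of the first $k$ steps is large, at most $3n/4$ numbers are exposed. A correct
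output then has $m_{k+1}\geq n/4\geq n/(2k)$, and step $k+1$ is large.

Every successful $z$-execution therefore has a large step with an increasing list,
which has probability at most $(k+1)2^{-2kn}$. Summing over the $2^{kn}$ strings
$z$ gives $(k+1)2^{-kn}\leq1/2$.
\end{proof}

\section{Applications}

We assume general position throughout. The three incremental algorithms are
classical, and only the locality conditions need a proof.

\subsection{Trapezoidal Map of Crossing Chains}

Consider $h$ polygonal chains, open or closed, with $n$ edges in all, inside a
rectangular domain. Let $X$ be the number of crossings, within a chain or between
chains. The trapezoidal map is obtained by drawing a vertical wall up and down from
each vertex and each crossing, as far as the next edge.

Prolong each edge symbolically by an infinitesimal length at both ends. Consecutive
edges now cross, and there are at most $X+n$ crossings. The segments are in general
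position: endpoints and crossings have distinct abscissae, no endpoint lies on
another segment, and no three segments are concurrent. The map of the chains is
recovered at the end by discarding the trapezoids of infinitesimal width.

The objects are these segments, each chain forms a run, and the anchor of a segment
is its left endpoint. The regions are the trapezoids. Each is defined by at most
four segments and is in conflict with the segments meeting its interior. The update
conditions hold~\cite{cs,by}. A crossing appears in a sample of size $r$ with
probability at most $r^2/n^2$, so we can take
\[
\varphi(r)=O\left(r+X\frac{r^2}{n^2}\right),\qquad\Phi=O(n+X).
\]
Let $M(R)$ be the trapezoidal map of $R$.

{\em Condition (L1).} A trapezoid is described by its top and bottom segments and
by the two points generating its walls. Name the segments by their insertion ranks,
and the points by the segments that define them. Two trapezoids are consecutive
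along one side of a segment exactly when the right point of the first is the left
point of the second. A radix sort on the triples (segment, side, point) thus links
the trapezoids along each side of each segment. Merging the two lists of each
segment by abscissa gives the plane graph in linear time. The anchor of a segment
of $R$ is one of the points just named.

{\em Condition (L2).} Follow the segment from its anchor. In each trapezoid
$\Delta$, scan the $\deg\Delta$ neighbors to find the next one. Summed over all
segments, this costs $O(\sum_\Delta n_\Delta\deg\Delta)$. As in~\cite{cs}, regard a
pair of adjacent trapezoids as a region, defined by at most eight segments and in
conflict with the segments in conflict with either trapezoid. By planarity at most
$3|\Emp(R)|$ pairs are empty. The sum $\sum_\Delta n_\Delta\deg\Delta$ is at most
twice their total number of conflicts, and Lemma~\ref{moments}, applied to the
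pairs, gives the required bound.

{\em Condition (L3).} Let $L_i$ consist of the cells meeting $O_i\cup O_{i+1}$,
which is connected. A segment meeting a closed trapezoid either defines it or is in
conflict with it. So $w(\Delta)\leq2(4+n_\Delta)$, and Lemma~\ref{moments} applies.

\begin{theorem}\label{chains}
The trapezoidal map of $h$ polygonal chains with $n$ edges and $X$ crossings, and
in particular the set of crossings, can be computed in $O(n+X+h\log h)$ expected
time.
\end{theorem}

This is optimal in the algebraic decision tree model, since the output has size
$\Omega(n+X)$ and the map of $h$ short segments on a line sorts them. For $X=0$ the
linear-time reduction of Fournier and Montuno~\cite{fm} then triangulates a polygon
with holes within the same bound, as was already known~\cite{chan}.

\subsection{Convex Hulls and Delaunay Triangulations Knowing a Spanning Forest}

Let $S$ be a set of points in the plane, each {\em lifted} to some height, such that
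every lifted point is a vertex of the lower convex hull. The projection of this
hull is the {\em regular triangulation} of $S$. Lifting to the paraboloid gives the
Delaunay triangulation.

\begin{theorem}\label{regular}
Let $T$ be a forest on $S$ with $k$ trees, given with the edges around each vertex
in angular order. If all but $D$ of its edges belong to the regular triangulation
of $S$, then this triangulation can be computed in $O(n+(k+D)\log n)$ expected
time. The degrees are arbitrary, and the wrong edges need not be known.
\end{theorem}
\begin{proof}
The domain is a triangle enclosing $S$. Its corners are added to every sample, with
symbolic heights so large that all the lower faces of $S$ persist. Let $M(R)$ be the
regular triangulation of $R$ and these corners. Each point is its own anchor. A
region is an edge together with its incident triangles. It is in conflict with the
points lifted strictly below the plane of one of these triangles. The update
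conditions hold and $\varphi(r)=O(r)$~\cite{cs}. Condition (L1) is immediate.

For a triangle $\Delta$ of $M(R)$, let $K(\Delta)$ be the set of points of $S$ lifted
on or below its plane. The {\em zone} of $v\in S$ is
$Z(v)=\{\Delta:v\in K(\Delta)\}$. It consists of the triangles incident to $v$ if
$v\in R$, and otherwise of those that the insertion of $v$ would destroy. In both
cases it includes all the triangles containing $v$. Its union is the union of the
triangles incident to $v$ in $M(R\cup\{v\})$, a simple polygon that is star-shaped
around $v$. A search through the zone proves (L2).

Root each tree and list its vertices in preorder, visiting the children of each
vertex in counterclockwise order. Concatenate these lists. Start a new run at each
new tree, and whenever the path of $T$ from $O_i$ to $O_{i+1}$ contains a wrong
edge. An edge lies on at most two such paths, so $h\leq k+2D$. It remains to
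construct the legs.

Let $u$ be a child of $v$, joined to it by a correct edge. The ray from $v$ through
$u$ leaves the polygon of $Z(v)$ at a point $x$ of some side. If $x$ is a corner,
take the side that starts at $x$ in counterclockwise order. Let $\tau(u)$ be the
triangle of $Z(v)$ on this side. We claim that
\begin{equation}\label{touch}
\text{$\tau(u)$ or a triangle adjacent to it belongs to $Z(u)$.}
\end{equation}
The line $\ell$ through the lifts of $v$ and $u$ supports an edge of the final lower
hull, so it is nowhere above the lower hull of the sample. Suppose first that $u$
lies on the segment $vx$. Then $\ell$ is on or below the plane of $\tau(u)$ at $v$
and at $x$, hence at $u$. Otherwise $x$ lies strictly between $v$ and $u$. Then the
side has a second triangle $\tau'$, which is not in $Z(v)$. The line $\ell$ is
strictly above the plane of $\tau'$ at $v$, and on or below it at $x$, hence below
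it at $u$. This proves (\ref{touch}). In particular $Z(v)\cup Z(u)$ is connected.

For a corner of the polygon of $Z(v)$, call {\em fan} the set of triangles of $Z(v)$
incident to this corner. A fan is connected, and the fans of consecutive corners
share a triangle. Let $u,u'$ be consecutive children of $v$, both joined to it by
correct edges. Their {\em bridge} consists of $\tau(u)$, $\tau(u')$, and the fans of
the corners whose direction from $v$ comes after that of $u$ and not after that of
$u'$. A bridge is connected, and each fan of $Z(v)$ is used by at most one bridge
at $v$.

Now let $O_i$ and $O_{i+1}$ be in the same run. If $O_{i+1}$ is the first child of
$O_i$, put $L_i=Z(O_i)\cup Z(O_{i+1})$. Otherwise $O_{i+1}$ is the next sibling of a
vertex $u$, which is $O_i$ or an ancestor of $O_i$. Let $L_i$ be the union of the
zones of the vertices on the path from $O_i$ to $u$, the bridge of $u$ and
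$O_{i+1}$, and $Z(O_{i+1})$. By (\ref{touch}), $L_i$ is connected.

Each zone is used in at most three legs, and a triangle of $Z(v)$ is in at most three
fans of $Z(v)$. Zones and fans thus contribute at most $6|K(\Delta)|$ to
$w(\Delta)$. Each $\tau(u)$ is used in at most two bridges. By (\ref{touch}),
$\tau(u)=\Delta$ implies that $u$ is in $K(\Delta)$ or in $K(\Delta')$ for a
neighbor $\Delta'$. Hence $w(\Delta)=O(\sum_F(1+n_F))$, the sum being over the
regions of the three edges of $\Delta$. Lemma~\ref{moments} gives (L3), and
Theorem~\ref{main} applies.
\end{proof}

\begin{corollary}
The following bounds hold for the expected time.
\begin{enumerate}
\item Let $n$ points in space be in convex position. Given a spanning subgraph of
the edges of their hull with $h$ components, and the cyclic order of its edges at
each vertex, the hull can be computed in $O(n+h\log h)$ time.
\item Given a spanning tree of $n$ points in the plane, all but $D$ of whose edges
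belong to the Euclidean minimum spanning tree, the Delaunay triangulation and the
minimum spanning tree can be computed in $O(n+D\log n)$ time.
\end{enumerate}
\end{corollary}
\begin{proof}
1. Extract a spanning forest, and a vertex $p$ of degree at most 1 in it. Linear
programming~\cite{megiddo} finds in $O(n)$ time a plane touching the hull only at
$p$. Choose coordinates in which $p$ is the origin and the other points have $z>0$,
and apply $(x,y,z)\mapsto(x/z,y/z,1/z)$. The faces not incident to $p$ become the
lower hull of the other points. The facets incident to $p$ correspond to the
boundary edges of its projection. Cyclic orders become angular orders, up to a
global reflection. Apply Theorem~\ref{regular} to the forest without $p$, with
$D=0$.

2. The minimum spanning tree consists of Delaunay edges and has degree at most 6.
So a vertex of degree $d$ in the given tree has at least $d-6$ wrong edges, and
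sorting around all the vertices costs $O(n+D\log n)$. Apply
Theorem~\ref{regular}, then the linear-time algorithm for minimum spanning trees of
planar graphs~\cite{ct}.
\end{proof}

If angular orders are not supplied for a correct spanning tree of degree at most
$d$, sorting first gives $O(n\log d)$, in place of the $O(nd\ls n)$ of~\cite{dev}.

\subsection{Skeleton of a Polygon with Holes}

Consider $h$ disjoint simple chains, open or closed, with $n$ edges in all. We want
the Vorono\"{\i} diagram of the edges, and allow square roots in the computation. To
resolve the ties at common endpoints, shorten each edge infinitesimally at both
ends. The objects are the resulting disjoint segments, each chain forms a run, and
the anchor of a segment is one of its endpoints. The domain is a rectangle around
the chains. Three remote points are added to every sample, so that the
Vorono\"{\i} cells of the segments are bounded and cover the domain.

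We use the regions of~\cite{dev}. A region is a Vorono\"{\i} edge $\Gamma$, defined
by at most four objects. It is in conflict with the segments that enter a maximal
empty disk centered on $\Gamma$. It is shown there that the update conditions hold,
that $\varphi(r)=O(r)$, and that the edges in conflict with a new segment form a
connected part of the diagram.

The diagram has curved edges, so we take a different subdivision for $M(R)$. A
{\em spoke} of $\Gamma$ joins a point of $\Gamma$ to its nearest point on one of the
two objects separated by $\Gamma$. Cut each bounded edge into its $O(1)$ straight or
parabolic arcs. The spokes of an arc sweep out a polygon with at most six sides,
namely the four extreme spokes and at most two portions of objects. These polygons
have disjoint interiors and cover the domain. Triangulate them and clip them to the
domain. Each region then accounts for $O(1)$ cells. Walking around the
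Vorono\"{\i} cells and merging the two sides of each segment builds $M(R)$ in linear
time. The endpoints of the segments of $R$ are vertices of this map, so (L1) holds.

Let $x$ lie on a spoke from $y\in\Gamma$ to an object $p$. The disk centered at $x$
and touching $p$ is contained in the empty disk centered at $y$. So any object
strictly nearer to $x$ than $p$ is in conflict with $\Gamma$.

Taking $x=a(O)$ with $O\notin R$, we obtain one conflict of $O$ from the cell of its
anchor. A search in the diagram, whose vertices have degree 3, finds the others in
time linear in their number. This is (L2).

For (L3), join $a(O_i)$ to $a(O_{i+1})$ by a curve that follows $O_i$, crosses the
infinitesimal gap, and follows $O_{i+1}$. Let $L_i$ be the set of cells it meets.
At each point of this curve, the nearest objects of $S$ are among $O_i$ and
$O_{i+1}$. So if the curve meets a cell of a region $F$, one of these two segments
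defines $F$ or is in conflict with $F$. Thus $w(\Delta)\leq2(4+n_F)$ for each cell
$\Delta$ of $F$, and Lemma~\ref{moments} applies.

\begin{theorem}
The Vorono\"{\i} diagram of the edges of $h$ disjoint simple chains with $n$ edges
in all, and hence the skeleton of a polygon bounded by them, can be computed in
$O(n+h\log h)$ expected time.
\end{theorem}

For the interior of one simple polygon, linear time is due to Chin, Snoeyink and
Wang~\cite{csw}. We know of no earlier proof of this bound for general $h$.

\section{Conclusion}

The factor $\ls n$ is the exact price of treating the computation of conflicts as a
black box. It disappears when the input is linked in a planar map. One algorithm
then solves all the applications of~\cite{dev} in linear expected time, and gives
optimal bounds for crossing chains, convex hulls and partly wrong spanning trees.

Two limitations remain. The algorithm relies on a linear-time separator
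decomposition, so we do not claim that it is as easy to implement as its
$O(n\ls n)$ predecessors. And although the search structure is deterministic, the
choice of the samples is not. We have not been able to derandomize it, and the
deterministic form of Chazelle's question is still open.

\end{document}
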